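\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[The approximation threshold of MAX-2-LIN(3)]{The Approximation Threshold of Two-Variable Linear Equations Modulo Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
MAX-2-LIN(3) asks for an assignment that satisfies as many equations $x_i-x_j\equiv b_{ij} \pmod 3$ as possible. The complex semidefinite programming algorithm of Goemans and Williamson achieves the ratio $0.793733\ldots$ We prove that this ratio is optimal, given the hardness of Unique Games. The best previous hardness factor was $0.8157\ldots$ The main step is a sharp Gaussian inequality: at the non-real correlation where the algorithm performs worst, three $120^\circ$ sectors are the unique most noise stable partition of $\C^n$ that is equivariant under the cube roots of unity. The proof separates radius and angle of one complex coordinate. Inequalities on two families of circles then reduce the problem, in every dimension, to explicit estimates for radial operators.
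\end{abstract}

\keywords{Hardness of Approximation; Unique Games; Complex Semidefinite Programming; Gaussian Noise Stability; Laguerre Expansion}

\maketitle

\section{Introduction}

Weighted systems of equations $x_i-x_j\equiv b_{ij}\pmod q$ are among the basic test cases for semidefinite programming. The task of maximizing the satisfied weight is called MAX-2-LIN($q$). For $q=2$, the optimal approximation ratio under the Unique Games Conjecture of \cite{Khot02} is known. It was determined by \cite{KKMO07} and \cite{MOO10} with the help of the Gaussian inequality of \cite{Borell85}. For $q=3$, an algorithm was given by \cite{GW04}, and whether it is optimal has remained open. \cite{Ragh08} showed that some semidefinite programming algorithm is optimal under the conjecture, but his result does not identify the ratio.

We first recall the algorithm. Put $\omega=e^{2\pi i/3}$, let $\Delta$ be the triangle with vertices $1,\omega,\omega^2$, and let $s(x)$ be the vertex closest to $x\in\C$. The relaxation assigns complex unit vectors to the variables. Each equation corresponds to an inner product $z=p_0+p_1\omega+p_2\omega^2\in\Delta$, written in barycentric coordinates, and contributes $p_0$ to the objective. The vectors are rounded by applying $s$ to a Gaussian projection. \cite{GW04} proved that the equation is then satisfied with probability
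\begin{equation}\label{eq:GW}
 \Pr\big(s(X)=s(Y)\big)=\frac13+\frac{3}{8\pi^2}\big[2A(p_0)-A(p_1)-A(p_2)\big],
\end{equation}
where $A(p)=\arccos^2\big((1-3p)/2\big)$ and $X,Y$ are standard complex Gaussian variables with correlation $z$. Since $A$ is convex, the worst case for given $p_0=p$ is $z=p+(1-p)\omega$. Write $P(p)$ for the resulting probability. The guarantee of the algorithm is
\[
 \beta=\min_{0<p\le1}\frac{P(p)}{p}=0.793733\ldots,
\]
and the minimum is attained at a point $p_*\in(0.7285,0.729)$.

On the hardness side, \cite{KKMO07} and \cite{IM12} related the problem to the Plurality is Stablest Conjecture and its Gaussian form. For three parts and small correlation this was proved by \cite{HT21}, and \cite{Heil23} obtained an explicit range. Recently, \cite{Heil26} reached all correlations in $[-1/2,2/5]$. This settles MAX-3-CUT and gives the hardness factor $0.8157\ldots$ for MAX-2-LIN(3). He points out that correlation about $0.615$ would give a better factor, and leaves this case open. All these results concern real correlations, that is $p_1=p_2$. There the ratio of \eqref{eq:GW} to $p_0$ does not fall below about $0.7964$, so a non-real correlation is needed to reach $\beta$.

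Let $X,X'$ be independent standard Gaussian vectors in $\C^n$, normalized by $E|X_j|^2=1$, and let $Y=zX+\sqrt{1-|z|^2}\,X'$. For $f\colon\C^n\to\C$ we consider
\[
 S(f)=\Re E\big[f(X)\overline{f(Y)}\big].
\]
If $f$ takes values in $\{1,\omega,\omega^2\}$, then $(1+2S(f))/3$ is the probability that $f(X)=f(Y)$. Long codes for linear equations can be folded, so we only need functions that are \textit{equivariant}, meaning $f(\omega x)=\omega f(x)$. We prove that, for $z=p_*+(1-p_*)\omega$, the sector function of one coordinate maximizes $S$ among equivariant maps into $\Delta$. It follows that $\beta$ is the approximation threshold under the Unique Games Conjecture. A proof of that conjecture has been announced by \cite{OpenAI26}; with it, the only remaining assumption is $\mathrm P\ne\mathrm{NP}$.

Separating the Gaussian kernel into radial and angular parts, and rearranging on circles, are ideas we take from \cite{HNPTW21} and \cite{Heil23,Heil26}. Those papers first reduce the dimension by a variational argument. That argument uses translations, which do not preserve equivariance, so we work in $\C^n$ directly. Equivariant partitions are also studied by \cite{Lu26}, for real correlations and a large number of parts.

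Section~\ref{sec:lin} linearizes $S$ at the sector function and proves the inequalities on circles. Section~\ref{sec:quad} treats the quadratic term and completes the Gaussian inequality. In Section~\ref{sec:hard} we derive the hardness result and compare it with earlier bounds, and Section~\ref{sec:concl} concludes. The explicit estimates are carried out in the Appendix. Decimals in inequalities are rounded in the safe direction.

\section{Linearization and inequalities on circles}\label{sec:lin}

Fix $p\in[0.7285,0.729]$ and write $z=p+(1-p)\omega=\rho e^{i\alpha}$. Then $\rho^2\le\eta:=0.4074$, $21.57^\circ<\alpha<21.64^\circ$, and
\begin{equation}\label{eq:const}
\begin{aligned}
 \rho\cos\alpha&\le0.5935, & \rho^2\cos2\alpha&\le0.2972,\\
 \rho^3\cos\alpha&\le0.2418, & \rho^4\cos4\alpha&\le0.0107 .
\end{aligned}
\end{equation}
Moreover, $\cos\ell\alpha<0$ for $5\le|\ell|\le12$.

We have $S(f)=\langle f,Tf\rangle$, where $T$ multiplies complex Hermite polynomials of bidegree $(a,b)$ by $\Re(z^a\bar z^b)=\rho^{a+b}\cos(a-b)\alpha$. An equivariant function has only components with $a-b\equiv1\pmod3$. We write points of $\C^n$ as $(x,y)$ with $x=re^{i\psi}\in\C$ and $y\in\C^{n-1}$, so that $t=r^2$ has density $e^{-t}$. For $f_*(x,y)=s(x)$ and $u=f-f_*$,
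\begin{equation}\label{eq:expand}
 S(f)-S(f_*)=2\Re\langle u,Tf_*\rangle+\langle u,Tu\rangle .
\end{equation}
The first term will be expressed as a cost for moving labels across the sector boundaries.

Consider a measurable $g\colon\mathbb R/2\pi\mathbb Z\to\Delta$ with barycentric coordinates $g_j=(1+2\Re(\omega^{-j}g))/3$, $j\in\mathbb Z_3$. The sector boundaries are at $\psi_j=(2j+1)\pi/3$. For $0<\phi<2\pi/3$ put
\[
 v_j^+(\phi)=g_j(\psi_j+\phi),\qquad v_j^-(\phi)=g_{j+1}(\psi_j-\phi),
\]
and, with $c=3\sqrt3/(2\pi)$,
\[
 \cC_g[W]=\frac{2c^2}{3}\sum_j\int_0^{2\pi/3}\big(v_j^+(\phi)+v_j^-(\phi)\big)W(\phi)\dd\phi .
\]
This functional is affine in $g$, and linear and monotone in $W$.

The Fourier coefficients of $s(e^{i\psi})$ are $\hat s(\ell)=(-1)^{(\ell-1)/3}c/\ell$ for $\ell\equiv1\pmod3$, and zero otherwise. Since $\omega^{j+1}-\omega^j=i\sqrt3e^{i\psi_j}$, the differences $d_\ell=\hat g(\ell)-\hat s(\ell)$ are
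\begin{equation}\label{eq:d}
 d_\ell=\frac{ic}{3}\sum_je^{i(1-\ell)\psi_j}\int_0^{2\pi/3}\big(v_j^-e^{i\ell\phi}-v_j^+e^{-i\ell\phi}\big)\dd\phi .
\end{equation}
In particular,
\begin{equation}\label{eq:lin}
 -2\hat s(\ell)\Re d_\ell=\cC_g\Big[\frac{\sin\ell\phi}{\ell}\Big],\qquad \ell\equiv1\pmod3 .
\end{equation}

Now let $\delta=\rho r/\sqrt{1-\rho^2}$ and $Z=\arg(\delta+X_1')$. Let $\Theta=Z\pm\alpha$ with an independent fair sign. Then $Te^{i\ell\psi}=m_{|\ell|}(r)e^{i\ell\psi}$, where $m_\ell(r)=E\cos\ell\Theta$. Write $\cC_r$ for the functional belonging to $g(\psi)=E_yf(re^{i\psi},y)$. Summing \eqref{eq:lin} gives
\begin{equation}\label{eq:cost}
 2\Re\langle u,Tf_*\rangle=-E\,\cC_r[W_r],\qquad
 W_r(\phi)=\sum_{\ell\ge1,\ 3\nmid\ell}m_\ell(r)\frac{\sin\ell\phi}{\ell}.
\end{equation}

The next two lemmas bound squared Fourier coefficients by such costs. The first holds without any symmetry.

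\begin{lemma}\label{lem:free}
Every $g$ satisfies
\begin{equation}\label{eq:riesz}
 |d_1|^2+|d_{-1}|^2+\frac{3}{\pi^2}|d_0|^2\le\cC_g[\sin\phi].
\end{equation}
If $0\le q\le\min\{2(a_1+a_2),\ 1.367a_1+0.42a_2,\ 1.367(a_1-a_2/2)\}$, then also
\begin{equation}\label{eq:mean}
 q|d_0|^2\le\cC_g\big[(a_1+a_2\cos\phi)\sin\phi\big].
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma_j=\pi\hat g_j(0)$, so that $\sum\gamma_j=\pi$. An arc maximizes the first Fourier coefficient for given mass, whence $|\hat g_j(1)|\le\sin\gamma_j/\pi$. Since $\sum_j\hat g_j(1)=0$, Parseval's identity on $\mathbb Z_3$ gives
\[
 |\hat g(1)|^2+|\hat g(-1)|^2=3\sum_j|\hat g_j(1)|^2\le\frac3{\pi^2}\sum_j\sin^2\gamma_j .
\]
Let $\gamma\le\pi/3$ be the smallest $\gamma_j$, and write the others as $(\pi-\gamma)/2\pm\chi$ with $0\le\chi\le\pi/2$. Then
\[
 \frac94-\sum_j\sin^2\gamma_j=\Big(\cos\gamma-\frac12\Big)^2+2\cos\gamma\sin^2\chi
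 \ge\frac14\Big(1-\frac{3\gamma}\pi\Big)^2+\frac{3\chi^2}{\pi^2}=|d_0|^2 .
\]
As $c^2=27/(4\pi^2)$, this and \eqref{eq:lin} prove \eqref{eq:riesz}.

Next put $M_j=\int(v_j^--v_j^+)$. These numbers are real, so \eqref{eq:d} yields $|d_0|^2\le(c^2/6)\sum M_j^2$. For $W\ge0$ let
\[
 \Lambda_W(M)=\inf\Big\{\int vW:\ 0\le v\le1,\ \int v=M\Big\}.
\]
This is the integral over $[0,M]$ of the increasing rearrangement of $W$ on $[0,2\pi/3]$. The inequality $q|d_0|^2\le\cC_g[W]$ follows if $\Lambda_W(M)\ge qM^2/4$ for $0\le M\le 2\pi/3$. By linear interpolation between neighboring rays in the $(a_1,a_2)$-plane, it suffices to treat
\[
 (a_1,a_2,q)=(1,-1,0),\quad(1,-0.4,1.2),\quad(1,0,1.367),\quad(1,2,0).
\]
The first and last cases only assert $W\ge0$.

The rearrangement of $\sin\phi$ is concave and vanishes at $0$. Hence $\Lambda_W(M)/M^2$ decreases, and its final value is $27/(8\pi^2)>1.367/4$.

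Finally, $W=(1-0.4\cos\phi)\sin\phi$ increases to $1$ on $[0,\pi/2]$ and is at least $1$ afterwards. For $M\le\pi/2$,
\[
 \Lambda_W(M)=1-\cos M-0.2\sin^2M\ge0.3M^2+\frac{M^4}{40}-\frac{2M^6}{225}\ge0.3M^2 .
\]
For larger $M$ we have $\Lambda_W(M)\ge0.8+M-\pi/2\ge0.3M^2$, by checking both endpoints.
\end{proof}

For equivariant $g$ we can also control the second harmonic. The exponential transform in the next proof is the classical tool for Markov's moment problem; see \cite{AK62}.

\begin{lemma}\label{lem:equi}
Suppose $g(\psi+2\pi/3)=\omega g(\psi)$. If $0\le3w_2\le4w_1$, then
\begin{equation}\label{eq:markov}
 w_1|\hat g(1)|^2+w_2|\hat g(-2)|^2\le c^2(w_1+w_2/4),
\end{equation}
or equivalently $w_1|d_1|^2+w_2|d_{-2}|^2\le\cC_g[(w_1+w_2\cos\phi)\sin\phi]$. Furthermore, $|d_\ell|^2\le2.07\,\cC_g[\sin\phi]$ for $|\ell|\ge4$.
\end{lemma}

\begin{proof}
Here $\hat g_0(0)=1/3$, and $\hat g(\ell)=3\hat g_0(\ell)$ for $\ell\equiv1\pmod 3$. Put $x_k=3\hat g_0(k)/c$. The function $\Phi(\zeta)=1/3+2\sum_{k\ge1}\hat g_0(k)\zeta^k$ has real part in $[0,1]$ on the unit disc. Therefore
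\[
 \frac{e^{i\pi\Phi(\zeta)}-1/2}{i\sqrt3/2}=1+2\kappa_1\zeta+2\kappa_2\zeta^2+\cdots
\]
has nonnegative real part. Its coefficients are $\kappa_1=e^{i\pi/3}x_1$ and $\kappa_2=e^{i\pi/3}(x_2+i\sqrt3x_1^2/2)$. Carath\'eodory's inequality $|\kappa_2-\kappa_1^2|\le1-|\kappa_1|^2$ becomes $|x_2-x_1^2/2|\le1-|x_1|^2$. Thus $|x_2|\le1-|x_1|^2/2$.

The function $w_1|x_1|^2+w_2(1-|x_1|^2/2)^2$ is convex in $|x_1|^2\in[0,1]$, with end values $w_2$ and $w_1+w_2/4$. This proves \eqref{eq:markov}, and the equivalent form follows from \eqref{eq:lin}.

For the last claim we may assume $\ell\equiv1\pmod3$. Rearrangement gives $|\hat g(\ell)|\le c$, so $M=|d_\ell|/c\le5/4$. The functions $v_j^\pm=v^\pm$ do not depend on $j$, and $\int v^++\int v^-\ge M$ by \eqref{eq:d}. Convexity of $\Lambda_{\sin}$ gives
\[
 \cC_g[\sin\phi]\ge4c^2\Big(1-\cos\frac M2\Big)\ge\frac{c^2M^2}2\Big(1-\frac{M^2}{48}\Big)\ge\frac{|d_\ell|^2}{2.07}. \qedhere
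\]
\end{proof}

\section{Analysis of the quadratic term}\label{sec:quad}

Decompose $u=\sum u_{k\ell}$, where $u_{k\ell}$ has frequency $k$ under rotation of $x$ alone and frequency $\ell$ under simultaneous rotation of $x$ and $y$. The corresponding subspace is spanned by the functions
\[
 e^{ik\psi}\varphi_j^{(|k|)}(t)H(y),\qquad
 \varphi_j^{(k)}(t)=\sqrt{\frac{j!}{(j+k)!}}\;t^{k/2}L_j^{(k)}(t).
\]
Here $L_j^{(k)}$ is a Laguerre polynomial, and $H$ is a Hermite polynomial of frequency $\ell-k$ and degree $|\ell-k|+2i$ with $i\ge0$. On this function $T$ has the eigenvalue
\begin{equation}\label{eq:eig}
 \rho^{|k|+|\ell-k|+2i+2j}\cos\ell\alpha .
\end{equation}

We dominate the radial part of $T$ by multiplication operators. Define weights $Q$ and $U$ by
\begin{equation}\label{eq:weights}
\begin{aligned}
 \frac1{Q(r)}&=\frac{1.3}r+0.4+0.3r^2+0.09e^{r^2/8},\\
 \frac1{U(r)}&=\frac{0.9}{r^2}+\frac{1.87}r+0.2r^2+0.07e^{r^2/8}.
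\end{aligned}
\end{equation}
They have to vanish at $0$ and at infinity, because the slope $W_r'(0)$ of the cost does.

For $k\ge0$ let $K_k$ act on $L^2(e^{-t}\dd t)$ by $K_k\varphi_j^{(k)}=\eta^j\varphi_j^{(k)}$. Let $K_k'$ have the eigenvalues $0,1,\eta,\eta^2,\ldots$ in the same basis. Denote by $N_k$ the best constant in $\langle h,K_kh\rangle\le N_kE[U|h|^2]$, with $Q$ in place of $U$ if $k=0$. Define $N_k'$ in the same way from $K_k'$. Finally, for $\ell\equiv1\pmod3$ put
\[
 h_1=0.635,\qquad h_{-2}=0.75,\qquad
 h_\ell=(\cos\ell\alpha)_+\,\rho^{|\ell|}\max_{0\le k\le|\ell|}N_k\quad(|\ell|\ge4).
\]

\begin{lemma}\label{lem:norms}
We have $N_0,N_1\le3.36$, $N_0'\le3.38$, $N_1'\le3.65$ and $N_2\le2.46$. The sequence $\eta^{k/2}N_k$ is nonincreasing for $k\ge1$. The numbers $h_\ell$ with $|\ell|\ge4$ are at most $0.04$, and their sum is at most $0.063$.
\end{lemma}

The proof is in Appendix~\ref{app:norms}. We also need to know that the cost is large enough to pay for these weights. Put
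\begin{gather*}
 \tilde Q=\max\{Q,\,0.825U\},\qquad q=\tilde Q-0.825U,\qquad \epsilon(r)=0.03r\,\mathbf 1_{\{r^2\le13\}},\\
 W_r^0(\phi)=\big(1.02U+\epsilon(r)+0.75U\cos\phi\big)\sin\phi .
\end{gather*}

\begin{lemma}\label{lem:budget}
For every $r>0$ and every $g$, we have $q(r)|d_0|^2\le\cC_g[W_r-W_r^0]$.
\end{lemma}

This is deduced from \eqref{eq:mean} in Appendix~\ref{app:budget}. We can now prove the Gaussian inequality.

\begin{theorem}\label{thm:main}
Let $z=p+(1-p)\omega$ with $0.7285\le p\le0.729$, and let $n\ge1$. Every measurable equivariant $f\colon\C^n\to\Delta$ satisfies
\[
 \frac{1+2S(f)}3\le P(p).
\]
Equality holds exactly when $f=f_*$ almost everywhere, after a unitary change of coordinates.
\end{theorem}

\begin{proof}
By \eqref{eq:GW}, $f_*$ gives equality. Suppose $S(f)\ge S(f_*)$. Choose coordinates in which the component of $f$ of bidegree $(1,0)$ is $\sigma x$ with $\sigma\ge0$. We show that $f=f_*$.

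\textit{The first Hermite level.} The $(1,0)$-component of $u$ is $-Dx$, where
\[
 D=\frac{c\sqrt\pi}2-\sigma=E[rD_r],\qquad D_r=\frac{\cC_r[\sin\phi]}{2c}\in[0,2c],
\]
by \eqref{eq:lin}. Let $f_\ell$ be the component of $f$ of total frequency $\ell$. From \eqref{eq:const} and $\|f\|\le1$,
\begin{align*}
 S(f)&\le0.5935\sigma^2+0.2418(\|f_1\|^2-\sigma^2)+0.2972\|f_{-2}\|^2\\
 &\qquad+0.0107(1-\|f_1\|^2-\|f_{-2}\|^2)\\
 &\le0.3517\sigma^2+0.2178 .
\end{align*}
The last step is \eqref{eq:markov} with $w_1=0.2311$ and $w_2=0.2865$, applied on the circles $\psi\mapsto e^{i\psi}(x,y)$. Since $S(f_*)\ge(3\beta p-1)/2\ge0.3673$, we obtain $D\le0.081$.

Split $D=D'+D''$ into the contributions of $t\le13$ and $t>13$. Direct integration gives $E[t/U;\,t>13]\le1.3\cdot10^{-4}$. Also $D_r^2\le\cC_r[\sin\phi]$. We use $D^2\le1.03D'^2+35D''^2$, the bound $D'^2\le0.081D'$, and the Cauchy--Schwarz inequality for $D''$. This yields
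\begin{equation}\label{eq:level1}
 \rho\cos\alpha\,D^2\le E\,\cC_r\big[(\epsilon(r)+0.003U)\sin\phi\big].
\end{equation}

\textit{The higher levels.} Put $e_{k\ell}(r)=E_y|u_{k\ell}(r,y)|^2$ and
\[
 w_{k\ell}=h_\ell U+0.25U\,\mathbf 1_{\{|k|=1\}}+(q+0.075U)\,\mathbf 1_{\{k=0\}}.
\]
We claim that
\begin{equation}\label{eq:upper}
 \langle u,Tu\rangle\le\rho\cos\alpha\,D^2+\sum_{k,\ell}E[w_{k\ell}e_{k\ell}].
\end{equation}
The first term accounts for bidegree $(1,0)$, that is, for $\ell=1$, $k\in\{0,1\}$ and $i=j=0$ in \eqref{eq:eig}. After its removal, the radial operator for these $k,\ell$ is at most $\rho^3\cos\alpha\,K_k'$ if $i=0$, and at most $\rho^3\cos\alpha\,K_k$ if $i\ge1$. In all other cases it is at most $\rho^{|k|+|\ell-k|}(\cos\ell\alpha)_+K_{|k|}$.

Now $|k|+|\ell-k|\ge\max\{|\ell|,2|k|-|\ell|\}$, and Lemma~\ref{lem:norms} gives $\eta^{k-m}N_k\le N_m$ for $k\ge m\ge1$. Table~\ref{tab:sectors} lists the weights that therefore suffice, together with lower bounds for $w_{k\ell}$. For $k=0$ these use $w_{0\ell}=\tilde Q-(0.75-h_\ell)U$ and $U\le\tilde Q/0.825$. In every row the last entry is at least the preceding one, which proves \eqref{eq:upper}.

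\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.2}
\caption{Sufficient and available weights.}\label{tab:sectors}
\begin{tabular}{cc|l|c}\hline
 $\ell$ & $|k|$ & sufficient weight & $w_{k\ell}\ge$\\ \hline
 $1$ & $0$ & $0.2418\cdot3.38\,Q\le0.82Q$ & $0.86Q$\\
 $1$ & $1$ & $0.2418\cdot3.65\,U\le0.883U$ & $0.885U$\\
 $1$ & $\ge2$ & $0.2418\cdot2.46\,U\le0.6U$ & $0.635U$\\
 $-2$ & $0$ & $0.2972\cdot3.36\,Q\le Q$ & $Q$\\
 $-2$ & $1$ & $0.2972\cdot3.36\,U\le U$ & $U$\\
 $-2$ & $\ge2$ & $0.2972\cdot2.46\,U\le0.74U$ & $0.75U$\\
 other & $0$ & $h_\ell Q\le0.04Q$ & $0.09Q$\\
 other & $\ge1$ & $h_\ell U$ & $h_\ell U$\\ \hline
\end{tabular}
\end{table}

\textit{The two families of circles.} Fix $r$. Averaging either of the functions
\[
 \psi\mapsto f(re^{i\psi},y),\qquad \psi\mapsto f(re^{i\psi},e^{i\psi}y)
\]
over $y$ gives the same result. Hence both families have the average cost functional $\cC_r$. By orthogonality in $y$, the first has $E_y|d_k|^2=\sum_\ell e_{k\ell}$, and the second has $E_y|d_\ell|^2=\sum_ke_{k\ell}$.

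To the first family we apply Lemma~\ref{lem:budget}, and \eqref{eq:riesz} multiplied by $0.25U$; note that $3/(4\pi^2)>0.075$. The second family is equivariant, and we apply Lemma~\ref{lem:equi} with the weights $h_\ell U$. Since $0.25+0.635+2.07\cdot0.063<1.016$, the sum of these inequalities is
\begin{equation}\label{eq:pay}
 \sum_{k,\ell}w_{k\ell}e_{k\ell}\le\cC_r\big[W_r-(\epsilon(r)+0.004U)\sin\phi\big].
\end{equation}

Inserting \eqref{eq:cost}, \eqref{eq:level1}, \eqref{eq:upper} and \eqref{eq:pay} into \eqref{eq:expand}, we arrive at
\[
 0\le S(f)-S(f_*)\le-0.001\,E\big[U\,\cC_r[\sin\phi]\big].
\]
Thus $E_yf(x,y)=s(x)$ for almost every $x$. The values of $s$ are extreme points of $\Delta$, so $f=f_*$ almost everywhere.
\end{proof}

\section{Hardness and comparison with earlier bounds}\label{sec:hard}

We use the Unique Games Conjecture in the form given in \cite{KKMO07}. An instance is a bipartite graph, regular on the left, with a permutation $\pi_{vw}$ of $\{1,\ldots,n\}$ on each edge. A labeling satisfies the edge if $\pi_{vw}$ maps the label of $w$ to that of $v$. The conjecture states that for every $\varepsilon'>0$ there is an $n$ for which it is NP-hard to distinguish value at least $1-\varepsilon'$ from value at most $\varepsilon'$.

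Let $\Omega=\{1,\omega,\omega^2\}$. A function on $\Omega^n$ is a polynomial in which each coordinate enters through $1$, $x_i$ or $\bar x_i$. Its influence $\mathrm{Inf}_i^{\le d}$ is the sum of the squared moduli of the coefficients of the monomials of degree at most $d$ that involve coordinate $i$.

We need the following case of the invariance principle \citep[Theorem~3.20]{MOO10}. For all $\gamma,\varepsilon>0$ there are $d$ and $\theta>0$ with this property. Suppose $F\colon\Omega^n\to[0,1]$ has all $\mathrm{Inf}_i^{\le d}\le\theta$, and multiply its part of degree $m$ by $(1-\gamma)^m$. Then the resulting polynomial, evaluated at standard complex Gaussians, has mean squared distance at most $\varepsilon$ from $[0,1]$.

The reduction below is that of \cite{KKMO07}, with one-sided noise.

\begin{corollary}\label{cor:hard}
Assume the Unique Games Conjecture. For every $\varepsilon>0$ it is NP-hard to distinguish MAX-2-LIN(3) instances of value at least $p_*-\varepsilon$ from instances of value at most $\beta p_*+\varepsilon$. Hence the Goemans--Williamson ratio $\beta$ is optimal unless $\mathrm P=\mathrm{NP}$.
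\end{corollary}

\begin{proof}
Take $x$ uniformly from $\Omega^n$. Form $x'$ by multiplying each coordinate by $\omega$, independently with probability $1-p_*$. The quadratic form $S_\Omega(F)=\Re E[F(x)\overline{F(x')}]$ weights the monomials of bidegree $(a,b)$ by $\Re(z^a\bar z^b)$, exactly as $S$ does.

Let $F\colon\Omega^n\to\Delta$ be equivariant, and let $\tilde F$ be its damped polynomial, regarded as a function on $\C^n$. Then $\tilde F$ is equivariant, $\|\tilde F\|\le1$, and $|S(\tilde F)-S_\Omega(F)|\le2\gamma/(1-\rho)$. Suppose the low-degree influences of $F$ are small. The invariance principle, applied to the barycentric coordinates, shows that $\tilde F$ is close in $L^2$ to its nearest-point projection onto $\Delta$. This projection is equivariant, so Theorem~\ref{thm:main} applies to it. Consequently there are $d$ and $\theta$, depending only on $\varepsilon$, such that
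\begin{equation}\label{eq:test}
 \max_i\mathrm{Inf}_i^{\le d}(F)\le\theta\quad\Longrightarrow\quad\frac{1+2S_\Omega(F)}3\le\beta p_*+\frac\varepsilon2 .
\end{equation}

Attach an equivariant table $F_w\colon\Omega^n\to\Omega$ to each right vertex $w$, with one variable for each orbit $\{x,\omega x,\omega^2x\}$. Choose a left vertex $v$, two independent neighbors $w,w'$, and a pair $(x,x')$. The test
\[
 F_w(x\circ\pi_{vw})=F_{w'}(x'\circ\pi_{vw'})
\]
is an equation of the required form. Its weight is its probability, which may be approximated by a rational number with negligible total error. If the game has value at least $1-\varepsilon'$, the coordinate functions of a good labeling pass with probability at least $(1-2\varepsilon')p_*$.

In general, the acceptance probability is $E_v(1+2S_\Omega(F_v))/3$, where $F_v(x)=E_wF_w(x\circ\pi_{vw})$. Suppose it exceeds $\beta p_*+\varepsilon$. By \eqref{eq:test}, at least a fraction $\varepsilon/2$ of the vertices $v$ have a coordinate $i$ with $\mathrm{Inf}_i^{\le d}(F_v)>\theta$. Give $v$ this label. By convexity, at least a fraction $\theta/2$ of its neighbors $w$ have low-degree influence at least $\theta/2$ at the matching label. Each $w$ has at most $2d/\theta$ such labels. Choosing one at random satisfies an expected fraction at least $\varepsilon\theta^2/(8d)$ of the edges. It remains to take $\varepsilon'$ smaller than this number.
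\end{proof}

Table~\ref{tab:comp} compares the bounds. The second row shows that even the full three-candidate Plurality is Stablest Conjecture would leave a gap in the reduction with symmetric noise.

\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.2}
\caption{Approximation factors for MAX-2-LIN(3).}\label{tab:comp}
\begin{tabular}{l|c|c}\hline
 & correlation & factor\\ \hline
 hardness, \cite{Heil26} & $0.4$ & $0.8157$\\
 limit of the test with symmetric noise & $\approx0.615$ & $0.7964$\\
 hardness, Corollary~\ref{cor:hard} & $\approx0.593+0.235i$ & $\beta=0.7937\ldots$\\
 algorithm, \cite{GW04} & & $\beta=0.7937\ldots$\\ \hline
\end{tabular}
\end{table}

\section{Conclusions}\label{sec:concl}

Given the hardness of Unique Games, the approximation threshold of MAX-2-LIN(3) is the constant $\beta$ of \cite{GW04}. Their algorithm achieves the same ratio when equations and inequations modulo three are mixed, so the threshold of that problem is $\beta$ as well.

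Theorem~\ref{thm:main} holds in every dimension, but it uses equivariance and covers only a short interval of correlations around the worst case. It does not settle the three-candidate Plurality is Stablest Conjecture for positive correlations. The best achievable value for every other completeness also remains to be determined.

\appendix

\section{Location of the worst case}

The function $A(p)$ is a power series in $1+3p$ with nonnegative coefficients, so $A$, $A'$ and $A''$ increase. We have
\[
 \frac{P(p)}p=\frac3{8\pi^2}\Big[2\,\frac{A(p)-A(0)}p+\frac{A(1)-A(1-p)}p\Big].
\]
The first quotient increases and the second decreases. Their endpoint values give $P(p)/p>1$ on $(0,1/4]$ and $P(p)/p>0.799$ on $[1/4,1/2]$.

On $[1/2,1)$ the function $P$ is strictly convex, so $pP'-P$ increases. The difference $P'-P/p$ is about $-3\cdot10^{-4}$ at $0.7285$ and about $3\cdot10^{-4}$ at $0.729$. This locates $p_*$.

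\section{Norms of the radial operators}\label{app:norms}

We prove Lemma~\ref{lem:norms}. Let $V$ be $1/Q$ for $k=0$ and $1/U$ otherwise. Then $N_k=\|K_k^{1/2}VK_k^{1/2}\|$, which is subadditive in $V$, and similarly for $N_k'$. By the Hille--Hardy formula, $\eta^{k/2}K_k$ corresponds on $L^2(\dd t)$ to the kernel
\begin{equation}\label{eq:HH}
 \frac1{1-\eta}\exp\Big(-\frac{1+\eta}{1-\eta}\cdot\frac{t+t'}2\Big)I_k\Big(\frac{2\sqrt{\eta tt'}}{1-\eta}\Big).
\end{equation}
It is positive and decreases in $k$. This gives the monotonicity claim.

\textit{The exponential term.} Define $\xi<1$ by $\xi+1/\xi=(1+\eta-(1-\eta)/8)/\sqrt\eta$. Then $\xi=0.7429\ldots$ and $\tau=\xi/\sqrt\eta\le1.164$. Multiplying \eqref{eq:HH} by $e^{(t+t')/16}$ and rescaling $t$ gives $\tau$ times the same kernel with $\xi^2$ in place of $\eta$. Hence $K_k^{1/2}e^{t/8}K_k^{1/2}$ has the eigenvalues $\tau^{k+1}\xi^{2j}$, and its norm is $\tau^{k+1}$.

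Its diagonal entry at $\varphi_0^{(k)}$ is $(8/7)^{k+1}$. By Ky Fan's inequality, its compression to the orthogonal complement of $\varphi_0^{(k)}$ has norm at most $\tau^{k+1}(1+\xi^2)-(8/7)^{k+1}$. After division by $\eta$, the norms belonging to $K_0'$ and $K_1'$ are therefore at most $1.63$ and $1.96$.

\textit{The powers of $t$.} Put $\gamma_l=(a)_l/l!$ and use $L_j^{(k)}=\sum_l\gamma_{j-l}L_l^{(k-a)}$. The matrix of $t^{-a}$ in the basis $\varphi_j^{(k)}$ has the entries
\[
 \sqrt{\frac{i!\,j!}{(i+k)!\,(j+k)!}}\ \sum_{l\le\min(i,j)}\gamma_{i-l}\gamma_{j-l}\frac{\Gamma(l+k+1-a)}{l!}.
\]
For the exponents $a\in\{1/2,1\}$ that occur, the $\gamma_l$ are nonincreasing and at most $1$. Thus these entries are positive and nonincreasing in $j\ge i$. By Vandermonde's identity, none exceeds the $(0,0)$ entry. The matrix of $t$ is tridiagonal, with diagonal $2j+k+1$ and off-diagonal $-\sqrt{(j+1)(j+k+1)}$.

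Let $G$ be the matrix of $V$ without its exponential term, and let $G^+$ be the matrix of the negative powers alone. By Schur's test, the norm belonging to $G$ is at most $\sup_i\sum_j\eta^j|G_{ij}|y_j/y_i$ for any positive sequence $y$. We take $y_j=1$ for $j\ge3$. For $k=0,1,2$ one has $|G_{23}|\le G^+_{23}$. So the supremum is at most $\max_{i\le3}(By)_i/y_i$, where for $i,j\le2$
\begin{gather*}
 B_{ij}=\eta^j|G_{ij}|,\qquad B_{i3}=\frac{\eta^3}{1-\eta}G^+_{i3},\qquad B_{3j}=\eta^jG^+_{j3},\\
 B_{33}=\frac{\eta^3}{1-\eta}G^+_{00}+\max_{m\ge3}\sum_{l\ge3}\eta^l|G_{ml}-G^+_{ml}|.
\end{gather*}
The last maximum is attained at $m=3$. For $K_k'$ we put $y_0=0$, omit row $0$, and divide by $\eta$. Rounded upwards, the matrices $B$ for $k=0,1,2$ are
\begin{gather*}
\begin{pmatrix}3.005&.348&.144&.083\\ .853&1.234&.068&.091\\ .865&.167&.561&.105\\ .721&.323&.153&.466\end{pmatrix},\quad
\begin{pmatrix}2.958&.383&.146&.081\\ .940&1.284&.146&.121\\ .879&.359&.568&.162\\ .709&.431&.236&.425\end{pmatrix},\\
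\begin{pmatrix}2.293&.111&.063&.031\\ .273&1.055&.029&.057\\ .374&.071&.484&.091\\ .266&.202&.132&.342\end{pmatrix}.
\end{gather*}
The test vectors in Table~\ref{tab:norms} give the five stated bounds.

\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.2}
\caption{Upper bounds for the radial norms.}\label{tab:norms}
\begin{tabular}{c|c|ccc}\hline
 & $y$ & powers & exponential & sum\\ \hline
 $N_0$ & $(3,1.35,1.1,1)$ & $3.253$ & $0.105$ & $3.358$\\
 $N_0'$ & $(0,2,1,1)$ & $3.225$ & $0.147$ & $3.372$\\
 $N_1$ & $(2.6,1.4,1.1,1)$ & $3.258$ & $0.095$ & $3.353$\\
 $N_1'$ & $(0,1.8,0.95,1)$ & $3.507$ & $0.138$ & $3.645$\\
 $N_2$ & $(4,1,1,1)$ & $2.345$ & $0.111$ & $2.456$\\ \hline
\end{tabular}
\end{table}

\textit{Large frequencies.} Let $k\ge3$. We bound the norms for the negative powers by their traces, using $\Gamma(k+1/2)/k!\le k^{-1/2}$. For the factor $t$, Schur's test with $y\equiv1$ gives $1.41(k+1)$. Therefore
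\[
 N_k\le n_k:=\frac{1.52}k+\frac{3.16}{\sqrt k}+0.282(k+1)+0.07\tau^{k+1}.
\]
This sequence is convex, with $n_3,n_4\le3.6\le n_{13}$, and $n_{k+1}\le\tau n_k$ for $k\ge13$. Hence $h_4\le0.0386$, and $h_\ell\le(\cos\ell\alpha)_+\rho^{|\ell|}n_{|\ell|}$ for $|\ell|\ge13$. The intermediate $h_\ell$ vanish.

From $\cos13\alpha\le0.2$ and $\cos14\alpha\le0.55$ we get $h_{13}\le0.0033$ and $h_{-14}\le0.0061$. The remaining terms sum to at most $\eta^8n_{16}(1+\xi)/(1-\xi^3)\le0.0149$. The total is below $0.063$.

\section{Proof of Lemma~\ref{lem:budget}}\label{app:budget}

For our range of $p$,
\begin{gather*}
 0.6853t\le\delta^2\le0.6873t,\qquad \delta\cos\alpha\ge0.7695r,\qquad \delta^2\sin^2\alpha\le0.0935t,\\
 \cos\alpha\ge0.9295,\qquad 0.728\le\cos2\alpha\le0.7296,\\
 0<\cos4\alpha\le0.065,\qquad |\cos5\alpha|\le0.313 .
\end{gather*}
The angle $Z$ has the density $\nu(\psi)=\pi^{-1}\int_0^\infty xe^{-|xe^{i\psi}-\delta|^2}\dd x$. It decreases in $|\psi|$, and
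\begin{equation}\label{eq:nu}
 \nu(\psi)-\nu(\pi-\psi)=\frac{\delta\cos\psi}{\sqrt\pi}e^{-\delta^2\sin^2\psi},\qquad \nu(\pi/2)=\frac{e^{-\delta^2}}{2\pi}.
\end{equation}
Its Fourier coefficients give $m_\ell=\lambda_\ell\cos\ell\alpha$ with
\begin{equation}\label{eq:lam}
 \lambda_\ell=\frac{\Gamma(\ell/2+1)}{\ell!}\,\delta^\ell\,{}_1F_1(\ell/2;\ell+1;-\delta^2).
\end{equation}
By Euler's integral, the last factor is positive and lies between $1-\ell\delta^2/(2\ell+2)$ and $1$. Both $m_1$ and $m_2$ are increasing and concave in $t$, because
\[
 \frac{\mathrm d\lambda_1}{\mathrm d\delta}=\frac{\sqrt\pi}2\,{}_1F_1(3/2;2;-\delta^2),\qquad
 \lambda_2=1-\int_0^1e^{-\delta^2x}\dd x .
\]
Finally, comparing Fourier series shows that
\begin{equation}\label{eq:Wprob}
 W_r(\phi)=\frac\pi3\Big[\Pr(|\Theta|<\phi)-\Pr\big(|\Theta-2\pi/3|<\phi\big)\Big],
\end{equation}
where distances are taken on the circle.

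\subsection*{Reduction for $t\le9$}

For $\ell\ge4$ and $0\le\phi\le2\pi/3$,
\[
 \frac{|\sin\ell\phi|}\ell\le\frac{1+\cos\phi}2\,\sin\phi .
\]
For $\ell=4$ this is clear if $\cos\phi\ge0$, and otherwise it is equivalent to $\cos3\phi\le1$. For $\ell\ge5$, the right side exceeds $1/5$ when $\phi\ge\pi/10$, and the left side is at most $\frac12\sin2\phi$ when $\phi\le\pi/10$.

Put $R=\sum_{\ell\ge4,\,3\nmid\ell}|m_\ell|$. It follows that $W_r-W_r^0\ge(a_1+a_2\cos\phi)\sin\phi$, where
\[
 a_1=m_1-R/2-0.03r-1.02U,\qquad a_2=m_2-R/2-0.75U .
\]
Write $\Sigma_+=m_1+m_2-R-0.03r$ and $\Sigma_-=m_1-m_2-0.03r$. By \eqref{eq:mean}, it suffices to verify
\begin{equation}\label{eq:three}
\begin{aligned}
 \tilde Q+2.715U&\le2\Sigma_+,\\
 \tilde Q+0.885U&\le0.8935\Sigma_++0.4735\Sigma_-,\\
 \tilde Q+0.057U&\le1.367(\Sigma_++3\Sigma_-)/4 .
\end{aligned}
\end{equation}
Replacing the hypergeometric factor in \eqref{eq:lam} by $1$ gives $R\le0.012t^2$ for $t\le2.5$.

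\subsection*{The range $t\le1$}

By \eqref{eq:lam},
\[
 m_1\ge0.6819r-0.1173r^3,\qquad 0.2494r^2-0.0572r^4\le m_2\le0.251r^2 .
\]
We also have
\[
 U/r\le0.12+0.42r-0.2r^2,\qquad \tilde Q/r\le0.775-0.25r-0.04r^2 .
\]
Indeed, the polynomials
\begin{gather*}
 (0.12+0.42r-0.2r^2)(0.9+1.87r+0.07r^2+0.2r^4)-r,\\
 (0.775-0.25r-0.04r^2)(1.3+0.49r+0.3r^3)-1
\end{gather*}
have all their Bernstein coefficients on $[0,1]$ above $0.007$. This gives the bounds for $U$ and $Q$, and the second majorant exceeds $0.825$ times the first.

After division by $r$, the differences between the two sides of \eqref{eq:three} are then at least
\begin{gather*}
 0.203-0.3915r+0.3484r^2-0.1384r^3,\\
 0.0099-0.017r+0.0566r^2-0.0348r^3,\\
 0.109+0.054r-0.109r^2-0.005r^3 .
\end{gather*}
These cubics also have positive Bernstein coefficients.

\subsection*{The range $1\le t\le2.5$}

Insert $e^{t/8}\ge1+t/8$ into \eqref{eq:weights} and minimize the resulting convex functions of $r$. This gives $U\le r/3$, $U\le0.49$ and $\tilde Q\le0.5$ for all $r$.

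In \eqref{eq:three} we use $\tilde Q\le0.5$, $U\le r/3$, $r\le0.6+5t/12$ and $R\le0.012t^2$. In the third inequality we also use $m_2\le0.042+0.161t$, which follows from the tangent at $t=1$. The left sides become affine in $t$ and the right sides concave, so only the endpoints need checking. At $t=1$ we have $m_1\ge0.5825$ and $m_2\ge0.2010$. At $t=2.5$ we have $m_1\ge0.7603$ and $m_2\ge0.3796$. The results are the first two rows of Table~\ref{tab:check}.

\subsection*{The range $2.5\le t\le9$}

Let $R^+$ be the part of $R$ that comes from positive $m_\ell$. Then $\Sigma_+=W_r'(0)-2R^+-0.03r$. By \eqref{eq:nu} and \eqref{eq:Wprob},
\[
 W_r'(0)\ge0.909re^{-0.0935t}-\tfrac13e^{-0.685t}.
\]
The first term is unimodal, so its minimum on an interval is at an endpoint. Furthermore,
\[
 R^+\le0.065\min\{1,\delta^4/12\}+0.2\lambda_{13}+0.55\lambda_{14}+\sum_{\ell\ge16,\,3\nmid\ell}\lambda_\ell .
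\]
Using \eqref{eq:lam} and the monotonicity of $m_1$ and $m_2$, we obtain:
\[
\begin{array}{c|ccc|cc}
 t & R^+\le & m_1\ge & m_2\le & \Sigma_+\ge & \Sigma_-\ge\\ \hline
 {[2.5,4]} & 0.0411 & 0.7603 & 0.4812 & 0.935 & 0.219\\
 {[4,6]} & 0.067 & 0.8267 & 0.5556 & 1.021 & 0.197\\
 {[6,9]} & 0.091 & 0.8628 & 0.6119 & 0.898 & 0.160
\end{array}
\]
On the first two intervals we use $U\le0.49$ and $\tilde Q\le0.5$. On the last one both weights decrease, with $U\le0.45$ and $\tilde Q\le0.38$. The remaining rows of Table~\ref{tab:check} complete the proof of \eqref{eq:three}.

\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.2}
\caption{The three inequalities \eqref{eq:three} for $1\le t\le9$.}\label{tab:check}
\begin{tabular}{c|ccc|ccc}\hline
 $t$ & \multicolumn{3}{c|}{left sides, at most} & \multicolumn{3}{c}{right sides, at least}\\ \hline
 $1$ & 1.421 & 0.800 & 0.520 & 1.482 & 0.828 & 0.611\\
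 $2.5$ & 1.986 & 0.985 & 0.532 & 2.031 & 1.064 & 0.642\\
 $[2.5,4]$ & 1.831 & 0.934 & 0.528 & 1.870 & 0.939 & 0.544\\
 $[4,6]$ & 1.831 & 0.934 & 0.528 & 2.042 & 1.005 & 0.550\\
 $[6,9]$ & 1.602 & 0.779 & 0.406 & 1.796 & 0.878 & 0.470\\ \hline
\end{tabular}
\end{table}

\subsection*{The range $t\ge9$}

Here \eqref{eq:weights} gives $Q\le0.825U$. So $q=0$, and we have to show $W_r\ge W_r^0$. Note that $\delta\ge2.483$ and $U\le0.366$.

First let $\phi\ge\alpha$. Then $W_r^0\le0.482\sin\phi+0.138(\sin2\phi)_+$. Comparison with a half-plane gives $\Pr(Z>\psi)\le\frac12\erfc(\delta\sin\psi)$ for $0\le\psi\le\pi/2$. In particular,
\[
 \Pr(Z>23.3^\circ)\le0.083,\quad \Pr(Z>2\alpha)\le0.01,\quad \Pr(|Z|>53^\circ)\le0.006 .
\]
With the symmetry of $Z$ and of the sign in $\Theta$, these bound the two probabilities in \eqref{eq:Wprob} as follows:
\[
\begin{array}{c|cc|cc}
 \phi & \text{first}\ge & \text{second}\le & W_r\ge & W_r^0\le\\ \hline
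 {[\alpha,\pi/4]} & 0.49 & 0.006 & 0.50 & 0.48\\
 {[\pi/4,\pi/2]} & 0.91 & 0.256 & 0.68 & 0.62\\
 {[\pi/2,2\pi/3]} & 0.994 & 0.506 & 0.51 & 0.49
\end{array}
\]

Now let $\phi\le\alpha$. Put $x_0=\delta\sin\alpha\cos\phi$ and $h=\delta\cos\alpha\sin\phi\le x_0$. Since $x_0^2>\log2$, we have $\cosh(2x_0x)\ge e^{x^2}$ at $x=x_0$. The same holds for $|x|\le x_0$, because $x^{-2}\log\cosh x$ decreases. Hence \eqref{eq:nu} gives
\[
 \Pr(|\Theta|<\phi)\ge\frac1{\sqrt\pi}\int_{-h}^he^{-(x_0+x)^2}\dd x
 \ge\frac{2\delta\cos\alpha}{\sqrt\pi}e^{-\delta^2\sin^2\alpha}\sin\phi .
\]
The second probability in \eqref{eq:Wprob} is at most $2\phi\,\nu(76^\circ)$. By \eqref{eq:nu}, this is less than $0.003$ times the last expression. Thus $W_r(\phi)\ge0.9re^{-0.0935t}\sin\phi$, and it remains to check
\[
 0.9re^{-0.0935t}\ge1.77U+\epsilon(r).
\]

For $r\le5.4$ we use $U\le5/t$ and multiply by $t$. The log-concave function $0.9r^3e^{-0.0935r^2}$ exceeds $10.4$ on $[3,\sqrt{13}]$ and $9.2$ on $[\sqrt{13},5.4]$. The required values are at most $10.26$ and $8.85$, respectively.

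For $r\ge5.4$, the weighted arithmetic-geometric mean inequality gives
\[
 1/U\ge0.2t+0.07e^{t/8}\ge0.159\sqrt r\,e^{3t/32}.
\]
This suffices, since $3/32>0.0935$ and $0.9\cdot0.159\cdot5.4^{3/2}>1.77$. \qed

\end{document}
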